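# Screening of static charges in massless two-dimensional QCD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Yang–Mills theory in 1+1 dimensions with a compact simple gauge group and coupling $g$, interacting with massless fermions in an arbitrary non-trivial representation. We prove that the potential between two conjugate static charges at distance $r$ is comparable to $g(1-e^{-gr})$, uniformly in the volume and with the ultraviolet cutoff removed. In particular, massless adjoint Majorana fermions screen fundamental charges. This behaviour was predicted by Gross, Klebanov, Matytsin and Smilga in 1995. The vanishing of the string tension was later explained by non-invertible symmetries, but to our knowledge had no mathematical proof.

## 1. Introduction

In the massless Schwinger model, two opposite static charges at distance $r$ have energy proportional to $1-e^{-\mu r}$, where $\mu$ is the photon mass. This remains true when the charges are fractional, so that no finite number of electrons can neutralize them [CJS75]. The computation is exact, because bosonization turns the model into a free field.

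Gross, Klebanov, Matytsin and Smilga [GKMS96] predicted the same phenomenon for $SU(N)$ gauge theory with a massless adjoint Majorana fermion. According to them, fundamental charges are screened although every dynamical field is neutral under the centre. Their main argument compares the model with a theory of $N$ fundamental flavours, which has the same current algebra [KS95]. They also obtained the potential $\mu(1-e^{-\mu r})$ from an abelian saddle point, and expected fluctuations to preserve its qualitative shape. The non-abelian model is interacting, and no exact solution is known.

The prediction has been debated. Cherman, Jacobson, Tanizaki and Ünsal [CJTU20] observed that anomalies of ordinary symmetries force screening only for charges of $N$-ality $N/2$, and argued that the other non-zero $N$-alities are confined. Komargodski, Ohmori, Roumpedakis and Seifnashri [KORS21] then derived complete deconfinement, at a physical level of rigour, from non-invertible topological lines. For light-cone and lattice studies see [DKP21, BPU24, DGPS26]. On the mathematical side, two-dimensional QCD was constructed in [KK87, LS94], but we know of no rigorous result on screening by adjoint matter.

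Our goal is to prove the prediction, including the shape of the potential up to constant factors. We work on an interval $[0,L]$ with reflecting ends. The spatial gauge field can then be gauged away, and the Hamiltonian becomes
$$H=H_{\rm free}+\frac{g^2}{2}\int_0^L|E(x)|^2\,dx .$$
By Gauss's law, $E(x)$ is the total colour charge, dynamical and static, to the left of $x$. The *static potential* $V$ is the ground state energy with the static charges minus the ground state energy without them.

### Main results

Let $G$ be a compact, simply connected simple Lie group. Let the massless Majorana fermions transform in any non-trivial real representation of $G$. This includes Dirac fermions and any number of flavours.

**Theorem A.** *Let $R$ be a non-trivial irreducible representation of $G$. There are $c,C>0$ such that, whenever $gL\ge1$, static charges $R$ and $\bar R$ placed anywhere in $[0,L]$ at distance $r$ satisfy*
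$$c\,g(1-e^{-gr})\le V\le C\,g(1-e^{-gr}).$$
*In particular, the string tension vanishes in every representation.*

**Theorem B.** *For any finite collection of static charges whose tensor product is neutral under the centre of $G$, one has $0\le V\le Cg$, uniformly in their positions and in $L\ge 1/g$.*

The precise versions are Theorems 2 and 1, respectively. The constants come partly from a compactness argument and are not explicit. We make no claim about the mass gap, Euclidean Wilson loops or massive fermions.

### Discussion of the proof

We first show that the fermion partition function twisted by a background gauge field is positive. This yields a diamagnetic inequality: adding an arbitrary matrix-valued function to $E(x)$ cannot lower the ground state energy. Such uses of positivity go back to [BFS79, VW84].

We apply this inequality three times. First, we exchange the fermions in a bounded region with those of a second, empty copy of the system, and treat the second copy as a background. This bounds the local kinetic energy of the ground state uniformly in $L$. Second, an argument modelled on the infrared bound of [KLS88] bounds the local electric flux. Third, a background concentrated near one static charge gives the lower bound in Theorem A.

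For the upper bound we act on the ground state by one operator near each static charge. These operators map between different positive energy representations of the loop group, and leave the electric field away from the charges unchanged. They must be smoothed to have finite energy. The main difficulty is to show that the smoothed operators do not almost annihilate the interacting ground state. This follows from the local energy bound and the finiteness of the Jones–Wassermann index [Was98, Ten24].

### Relation to the work of Komargodski, Ohmori, Roumpedakis and Seifnashri

The argument of [KORS21] replaces a segment of a Wilson line by a topological line with charged operators at its ends. Our trial state is an operator version of this picture, and the mechanism is theirs. What we add is the analysis of the interacting ground state, which shows that the replacement gives a non-zero state of bounded energy cost in any volume. The lower bound on $V$ does not use this symmetry directly.

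## 2. Background and formulation of main results

### 2.1. Free fermions and currents

Let $t^a$ be Hermitian generators of $G$ with $[t^a,t^b]=i\sum_c\mathsf f_{abc}t^c$. We normalize them by $\sum_{c,e}\mathsf f_{ace}\mathsf f_{bce}=2h^\vee\delta_{ab}$, where $h^\vee$ is the dual Coxeter number. Let $S=\mathbb R^d$ be the representation of the fermions. Its level is the positive integer $k$ given by $\operatorname{tr}_St^at^b=2k\delta_{ab}$.

Put $\mathbb T=\mathbb R/2L\mathbb Z$, and let $|y|\in[0,L]$ be the distance from $y\in\mathbb T$ to $0$. We write $f=\sum\hat f_ne_n$, where $e_n(x)=e^{i\omega_nx}$ and $\omega_n=\pi n/L$. The Sobolev norms are $\|f\|_{H^s}^2=2L\sum(1+|\omega_n|)^{2s}|\hat f_n|^2$.

The Fock space $\mathcal F$ is generated from the vacuum $\Omega$ by operators $\psi^i_r=(\psi^i_{-r})^*$, where $r\in\mathbb Z+\frac12$ and $1\le i\le d$. They satisfy $\{\psi_r^i,\psi_s^j\}=\delta_{ij}\delta_{r+s,0}$, and $\psi_r^i\Omega=0$ for $r>0$. Let $\psi(x)=(2L)^{-1/2}\sum\psi_re_{-r}(x)$. The two chiral components of the fermion at $x\in[0,L]$ are $\psi(x)$ and $\psi(-x)$. They are equal at $0$ and opposite at $L$, which is the bag boundary condition.

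The currents and the stress tensor are
$$J^a(f)=\frac12\int_{\mathbb T} f:\!\psi\cdot t^a\psi\!:\;=\sum\hat f_nJ^a_n,\qquad T(w)=\frac i2\int_{\mathbb T} w:\!\psi\cdot\psi'\!:\;=\frac\pi L\sum\hat w_nL_n .$$
The free Hamiltonian is $T(1)$, and $e^{-tL_0}$ is of trace class for $t>0$. We have
$$[J^a(f),J^b(u)]=i\sum_c\mathsf f_{abc}J^c(fu)+\frac{k\delta_{ab}}{2\pi i}\int f'u,\qquad [T(1),J^a(f)]=iJ^a(f').\tag{2.1}$$
The central term vanishes when $f$ and $u$ are both even. For $F=\sum F^at^a$ with real $F^a$ we put $J(F)=\sum J^a(F^a)$. The operators $J^a(1)$ generate the action of $G$.

Let $\mathcal Q=D(L_0^{1/2})$ and $\mathcal D=\bigcap_nD(L_0^n)$. We write $\langle A\rangle_\Phi=\langle\Phi,A\Phi\rangle$, in the sense of forms when necessary. Standard domain properties are recalled in the Appendix. Identities and estimates proved on $\mathcal D$ will be extended by continuity without comment.

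### 2.2. The Hamiltonian

Let $\eta_\delta\ge0$ be a smooth even mollifier supported in $(-\delta,\delta)$. For $x\in[0,L]$ set $f_x=\eta_\delta*1_{[-x,x]}$, a function on $\mathbb T$.

A *background* is a family $b=(b^a)$ of piecewise constant functions on $[0,L]$ with values in Hermitian operators on a finite-dimensional Hilbert space $\mathcal K$. On $\mathcal F\otimes\mathcal K$ we define
$$H^\delta(b)=T(1)+\frac{g^2}2\sum_a\int_0^L\big(J^a(f_x)+b^a(x)\big)^2dx .$$
Let $c_\delta=\frac{g^2}2\sum_a\int_0^L\|J^a(f_x)\Omega\|^2dx$. This constant does not depend on $b$.

**Proposition 2.1.** *The operator $H^\delta(b)$ is self-adjoint on $D(L_0)\otimes\mathcal K$ and has compact resolvent. As $\delta\to0$, the operators $H^\delta(b)-c_\delta$ are uniformly bounded below and converge in the norm resolvent sense.*

Static charges in irreducible representations $R_1,\dots,R_n$ at points $x_1,\dots,x_n\in[0,L]$ correspond to
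$$\mathcal K=R_1\otimes\dots\otimes R_n,\qquad b^a(x)=\sum_{i:\,x_i<x}t_i^a.\tag{2.2}$$
We call the charges *neutral* if the centre $Z$ of $G$ acts trivially on $\mathcal K$. The physical states are the $G$-invariant vectors in $\mathcal F\otimes\mathcal K$, that is, those with $E(L)=0$. Non-zero physical states exist for neutral charges, by the first paragraph of the proof of Lemma 6.1.

Let $\mathcal E^\delta$ be the lowest eigenvalue of $H^\delta(b)$ on physical states, and let $\mathcal E_0^\delta$ be the same quantity without static charges. Put
$$V^\delta=\mathcal E^\delta-\mathcal E_0^\delta,\qquad V=\lim_{\delta\to0}V^\delta .$$
The limit exists by Proposition 2.1.

### 2.3. Formulation of main results

**Theorem 1.** *Let $R_1,\dots,R_n$ be neutral. There is $C=C(G,S,R_1,\dots,R_n)$ such that $0\le V\le Cg$ whenever $gL\ge1$ and $x_1,\dots,x_n\in[0,L]$.*

**Theorem 2.** *Let $R_1=R$ be non-trivial, $R_2=\bar R$ and $r=x_2-x_1>0$. Let $C_R$ be the value of $\sum_a(t^a)^2$ in $R$. There are $c,C>0$, depending only on $G,S,R$, such that for $gL\ge1$*
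$$c\min(g^2r,g)\le V\le\min\big(\tfrac12C_R\,g^2r,\;Cg\big).$$

### 2.4. Units and conventions

Multiplying all lengths by $s$ and dividing $g$ by $s$ divides $H^\delta(b)$ by $s$. In proving the theorems we may therefore assume that
$$L\in\mathbb Z,\qquad L\ge20,\qquad g_0/2\le g\le g_0,\qquad\delta\le1/20,$$
where $g_0\le1/20$ is a constant fixed in Proposition 5.2. Constants $C$ may depend on $G,S,R_1,\dots,R_n$, but never on $L$, $\delta$ or any position. We usually omit the superscript $\delta$.

For an integer $0\le j<L$ let $K_j^s=\{y\in\mathbb T:\ j-s\le|y|\le j+1+s\}$. The sets $K_j^0$ are called *cells*. We call a smooth real function *local* if its support meets a bounded number of cells and it is bounded together with its first derivative. The bounds are understood to be uniform in $L$, $\delta$ and positions.

Local functions have bounded $H^1$ norm. If the bound on the derivative is weakened to a bound on the total variation, then $|\hat f_n|\le CL^{-1}(1+|\omega_n|)^{-1}$, so the $H^{1/3}$ norm is still bounded.

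Fix a smooth function $\alpha_*:\mathbb R\to[0,\pi/2]$ that equals $\pi/2$ on $[-1.1,2.1]$ and is supported in $[-1.2,2.2]$. Put
$$\alpha_j(y)=\alpha_*(|y|-j),\qquad\chi_j=\sin\alpha_j .$$
These are local functions supported in $K_j^2$, and $\chi_j=1$ on $K_j^1$.

### 2.5. Organization of the paper

Section 3 bounds currents by the local energy and proves Proposition 2.1. Section 4 proves the diamagnetic inequality, and Section 5 deduces from it local bounds on low-energy states. The screening operators are built in Section 6, and the theorems are proved in Section 7. The Appendix states the results on loop groups that we use.

## 3. Local estimates for the currents

The estimates of this section extend componentwise to vectors with values in an auxiliary Hilbert space.

### 3.1. Local energy

For a smooth real function $\chi$ define
$$h_\chi(\Phi)=\frac1{2L}\sum_a\mathop{{\sum}'}_{n\ge0}\|J^a(\chi e_n)\Phi\|^2,\qquad\|\Phi\|_\chi^2=\|\Phi\|^2+h_\chi(\Phi).$$
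The prime means that the term $n=0$ has weight $\frac12$. This definition also makes sense in every irreducible level $k$ module $\mathcal H_\lambda$. Let $T^{\mathfrak g}$ be the Sugawara stress tensor (A.1). The following identity is a version of the quantum inequality of Fewster and Eveson [FE98].

**Lemma 3.1.** *In $\mathcal F$ and in each $\mathcal H_\lambda$ we have*
$$h_\chi(\Phi)=\frac{k+h^\vee}{2\pi}\langle T^{\mathfrak g}(\chi^2)\rangle_\Phi+\frac{k\dim G}{16\pi^2}\|\Phi\|^2\int\chi'^2 .\tag{3.1}$$
*In $\mathcal F$ we also have*
$$0\le h_\chi(\Phi)\le\frac{k(d-1)}{2\pi}\Big(\langle T(\chi^2)\rangle_\Phi+\frac d{16\pi}\|\Phi\|^2\int\chi'^2\Big).\tag{3.2}$$

*Proof.* Fix $a$ and let $B_n=J^a(\chi e_n)=\sum_q\hat\chi_{q-n}J^a_q$. Then
$$B_n^*B_n=\;:\!B_{-n}B_n\!:+\,k\sum_{l>n}(l-n)|\hat\chi_l|^2 .$$
The normal ordered term is even in $n$. Its primed sum is therefore half of its sum over $\mathbb Z$, which gives $\frac12\sum_{p,q}\widehat{(\chi^2)}_{p+q}:\!J^a_pJ^a_q\!:$. These sums converge absolutely as forms on smooth vectors. The scalar terms sum to $\frac k2\sum_{l>0}l^2|\hat\chi_l|^2=\frac{kL}{8\pi^2}\int\chi'^2$. This proves (3.1).

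Now apply the same computation to the currents of $\mathfrak{so}(d)$, in a basis with $\operatorname{tr}t^At^B=2\delta_{AB}$. In this case $k+h^\vee$ becomes $d-1$ and the Sugawara tensor is $T$. We may choose the basis to contain the matrices $t^a/\sqrt k$. Discarding the remaining squares gives (3.2). ∎

For a unit vector $\Phi\in\mathcal Q$ put $M(\Phi)=1+\max_j|\langle T(\chi_j^2)\rangle_\Phi|$.

**Lemma 3.2.** *If $w$ is local, then $|\langle T(w)\rangle_\Phi|+\|\Phi\|_w^2\le CM(\Phi)$.*

*Proof.* Let $w_0=\sum\chi_j^2$, summed over the cells that meet the support of $w$. Then $w_0\ge1$ near this support. With $A=1+\sup|w|$ we have
$$Aw_0\pm w=\sum_j\Big(\chi_j\sqrt{A\pm w/w_0}\Big)^2 .$$
This is a sum of boundedly many squares of local functions. By (3.2), $T(Aw_0\pm w)\ge-C$, which bounds $\langle T(w)\rangle_\Phi$. Applying this to $w^2$ and using (3.2) again bounds $\|\Phi\|_w^2$. ∎

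### 3.2. Products of currents

We write $:\!J^a(f)J^a(u)\!:\;=J^a(f)J^a(u)-\langle J^a(f)J^a(u)\rangle_\Omega$. By (2.1), this is symmetric in $f$ and $u$.

**Lemma 3.3.** *Assume that $|\chi|\le1$ and that $\int\chi'^2$ is bounded. Let $f,u$ be smooth real functions with $\chi f=f$ and $\chi u=u$. Then*
$$\|J^a(f)\Phi\|\le C\|f\|_{H^1}\|\Phi\|_\chi,\tag{3.3}$$
$$|\langle\Phi,J^a(f)\Phi'\rangle|\le C\|f\|_{L^2}\|\Phi\|_\chi\|\Phi'\|_\chi,\tag{3.4}$$
$$|\langle\Phi,:\!J^a(f)J^a(u)\!:\Phi'\rangle|\le C\|f\|_{H^{1/3}}\|u\|_{H^{1/3}}\|\Phi\|_\chi\|\Phi'\|_\chi.\tag{3.5}$$

*Proof.* Let $\phi$ have only non-negative Fourier modes, and put $D=J^a(\chi\phi)$. The Cauchy–Schwarz inequality and (2.1) give
$$\|D\Phi\|\le C\|\phi\|_{L^2}\|\Phi\|_\chi,\qquad\|D^*\Phi\|^2-\|D\Phi\|^2=\frac k{2\pi}\|\Phi\|^2\operatorname{Im}\int\chi^2\phi'\bar\phi .\tag{3.6}$$
Write $f=\phi+\bar\phi$ with such a $\phi$ and with $\hat\phi_0$ real. Then $J^a(f)=D+D^*$, and (3.3) and (3.4) follow.

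By polarization, it suffices to prove (3.5) for $u=f$, $\Phi'=\Phi$ and $\|f\|_{H^{1/3}}=1$. Let $\phi_p$ be the part of $\phi$ with $2^p\le1+\omega_n<2^{p+1}$, and put $D_p=J^a(\chi\phi_p)$. By (3.6),
$$\|D_p\Phi\|\le C2^{-p/3}\|\Phi\|_\chi,\qquad\|D_p^*\Phi\|\le C2^{p/6}\|\Phi\|_\chi .$$
Let $J_P=\sum_{p\le P}(D_p+D_p^*)$ and expand $J_P^2$. All commutators between the factors are scalars. In a term with indices $p\le q$ we may therefore move $D_q$ to the right, or $D_q^*$ to the left, at the cost of a scalar. Hence there is a number $\gamma_P$ such that for all $\Phi$
$$\big|\langle J_P^2\rangle_\Phi-\gamma_P\|\Phi\|^2\big|\le C\sum_{p\le q}2^{p/6-q/3}\|\Phi\|_\chi^2\le C\|\Phi\|_\chi^2 .$$
Taking $\Phi=\Omega$ and using (3.1), we see that $|\gamma_P-\langle J_P^2\rangle_\Omega|\le C$. Letting $P\to\infty$ finishes the proof. ∎

### 3.3. Proof of Proposition 2.1

In this proof the constants may depend on all parameters. Write $H^\delta(b)=T(1)+\mathcal V$. The operator $\mathcal V$ is $T(1)$-bounded. For $B=J^a(f_x)+b^a(x)$, formula (2.1) gives
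$$\operatorname{Re}\langle T(1)\Phi,B^2\Phi\rangle=\langle T(1)\rangle_{B\Phi}+\tfrac12\langle[B,[B,T(1)]]\rangle_\Phi\ge-\frac k{4\pi}\|\Phi\|^2\int f_x'^2 .$$
Therefore $\|\mathcal V\Phi\|\le C(\|(T(1)+s\mathcal V)\Phi\|+\|\Phi\|)$ uniformly in $s\in[0,1]$. Finitely many applications of the Kato–Rellich theorem give self-adjointness on $D(L_0)\otimes\mathcal K$. In particular the resolvent is compact.

As $\delta\to0$, we have $f_x\to1_{[-x,x]}$ in $H^{1/3}$, uniformly in $x$. By Lemma 3.3 with $\chi=1$, the forms $q_\delta$ of $H^\delta(b)-c_\delta$ converge in the norm of bounded forms on $\mathcal Q\otimes\mathcal K$. Fix $\delta_0$ such that $|q_\delta-q_{\delta_0}|\le\frac12(T(1)+1)$ for $\delta\le\delta_0$. Then $q_\delta\ge\frac12T(1)-c_{\delta_0}-\frac12$. The limit form is thus closed and bounded below, and norm resolvent convergence follows. ∎

## 4. Twisted partition function and the diamagnetic inequality

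In this section we rescale to $L=\pi$, so that $T(1)=L_0$.

### 4.1. Positivity

**Lemma 4.1.** *Let $F_l=\sum_aF_l^at^a$, where the $F_l^a$ are even real trigonometric polynomials. Let $\tau_l\ge0$ and $t=\sum\tau_l>0$. Then the operator*
$$\Gamma=e^{-\tau_1L_0}e^{iJ(F_1)}\cdots e^{-\tau_mL_0}e^{iJ(F_m)}$$
*has positive trace on $\mathcal F$.*

*Proof.* Consider the antiunitary operator that fixes $\Omega$ and commutes with all $\psi_r^i$. The matrices $it^a$ and the Fourier coefficients of $F_l^a$ are real, so this operator commutes with $\Gamma$. Hence $\operatorname{tr}\Gamma$ is real. When all $F_l$ are replaced by $sF_l$, the trace is continuous in $s$ and positive at $s=0$. It therefore suffices to show that the trace never vanishes.

For a $2\pi$-antiperiodic $\mathbb C^d$-valued function $\phi$ put $\psi[\phi]=\sum\hat\phi_r\cdot\psi_r$. If $\phi$ is entire, then
$$e^{iJ(F)}\psi[\phi]=\psi[e^{iF}\phi]e^{iJ(F)},\qquad e^{-\tau L_0}\psi[\phi]=\psi[\phi(\cdot-i\tau)]e^{-\tau L_0}.$$
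Thus $\Gamma\psi[\phi]=\psi[\Lambda\phi]\Gamma$, where $(\Lambda\phi)(z)=\gamma(z)\phi(z-it)$. Here $\gamma$ is an entire periodic function with values in complex orthogonal matrices.

*Step 1. The equation $\Lambda\xi=-\xi$ has no non-zero entire antiperiodic solution.* This is the absence of zero modes for the bag boundary condition. Put $q_\phi(z)=\overline{\phi(-\bar z)}\cdot\phi(z)$, an entire $2\pi$-periodic function. Since $F_l(-\bar z)^*=F_l(z)$, multiplying $\phi$ by $e^{iF_l}$ does not change $q_\phi$. Shifting the argument of $\phi$ by $-i\tau$ shifts that of $q_\phi$ by $-i\tau$.

If $\Lambda\xi=-\xi$, then $q_\xi$ is doubly periodic and hence constant. But $q_\xi(is)=|\xi(is)|^2\ge0$ for real $s$, whereas $q_\xi(\pi)=-|\xi(\pi)|^2\le0$. So $\xi$ vanishes on the imaginary axis, and therefore everywhere.

*Step 2. The functions $\phi+\Lambda\phi$ are dense in $L^2$.* Suppose that $\xi\in L^2$ annihilates them under the bilinear pairing, and set $\eta=-\gamma^{\mathsf T}\xi$. Taking $\phi=e^{-irz}v$ with $v\in\mathbb C^d$ gives $\hat\xi_r=e^{-rt}\hat\eta_r$. Hence $\eta$ extends holomorphically to the strip $0<\operatorname{Im}z<t$. Its $L^2$ boundary values satisfy $\eta(\cdot+it)=\xi=-\gamma\eta$.

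The relation $\eta(z+it)=-\gamma(z)\eta(z)$ now extends $\eta$ to an entire function. Then $\xi=\eta(\cdot+it)$ is entire and $\Lambda\xi=-\xi$. By Step 1, $\xi=0$.

*Step 3. Conclusion.* Assume that $\operatorname{tr}\Gamma=0$. We claim that $\operatorname{tr}(\Gamma Y)=0$ for every monomial $Y$ in the fermions. For odd degrees this holds by parity. For even degrees we use induction. If $Y$ has odd degree, cyclicity of the trace gives
$$\operatorname{tr}\big(\Gamma\,\psi[\phi+\Lambda\phi]\,Y\big)=\operatorname{tr}\big(\Gamma\,\{\psi[\Lambda\phi],Y\}\big).$$
The anticommutator is a combination of monomials of degree $\deg Y-1$, so the right-hand side vanishes by the induction hypothesis. Step 2 gives the claim in degree $\deg Y+1$.

The fermions act irreducibly on $\mathcal F$, so the claim forces $\Gamma=0$. This is impossible, since $\Gamma$ is injective. ∎

### 4.2. The diamagnetic inequality

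**Proposition 4.2.** *For every background $b$, we have $H(b)\ge\mathcal E_0$ on the whole of $\mathcal F\otimes\mathcal K$.*

*Proof.* Replace the integral over $x$ by Riemann sums, and the $f_x$ by trigonometric polynomials. The resulting forms are bounded below by $L_0$ and converge in norm on $\mathcal Q\otimes\mathcal K$. It is thus enough to treat
$$H(b)=L_0+\sum_{l,a}(B_l^a)^2,\qquad B^a_l=J^a(u_l)+b_l^a,$$
where $u_l$ are finitely many even real trigonometric polynomials. The argument of Section 3.3 applies to this operator, so smooth vectors form a core for it.

Let $\xi_l^a$ be independent standard Gaussian variables, and define
$$P_b(\tau)=e^{-\tau L_0/2}\;\mathbb E\exp\Big(i\sqrt{2\tau}\sum\xi_l^aB_l^a\Big)\;e^{-\tau L_0/2}.$$
This is a self-adjoint contraction of trace class. On smooth vectors, its derivative at $\tau=0$ is $-H(b)$. By Chernoff's theorem [Che68], $P_b(1/n)^n\to e^{-H(b)}$ strongly.

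The unitary under the expectation is the tensor product of some $e^{iJ(F)}$, with $F$ even, and a unitary on $\mathcal K$. Lemma 4.1 therefore gives
$$\operatorname{tr}P_b(\tau)^{2n}\le\dim\mathcal K\cdot\operatorname{tr}P_0(\tau)^{2n},$$
where $P_0$ acts on $\mathcal F$. Letting $n\to\infty$, we get $\|P_b(\tau)\|\le\|P_0(\tau)\|$.

Elements $\gamma\in G$ act as $e^{iJ(F)}$ with constant $F$, so Lemma 4.1 also gives $\operatorname{tr}(P_0(\tau)^{2n}\gamma)>0$. Since $P_0(\tau)$ commutes with $G$, the top eigenspace of $P_0(\tau)^2$ is a representation with non-negative character. It therefore contains an invariant vector. Hence there is an invariant unit eigenvector $\Phi_\tau$ of $P_0(\tau)$ with eigenvalue $\pm\|P_0(\tau)\|$.

For some $A$ independent of $\tau$ we have
$$\langle e^{-\tau L_0}\rangle_{\Phi_\tau}\ge\|P_0(\tau)\|\ge\langle P_0(\tau)\rangle_\Omega\ge1-A\tau .$$
So for $s\le1/\tau$, the component of $\Phi_\tau$ in $\{L_0>s\}$ has squared norm at most $2A/s$. A subsequence of $\Phi_{1/n}$ thus converges to an invariant unit vector $\Phi$. Along this subsequence,
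$$\|e^{-H(b)}\|\le\liminf\|P_b(1/n)\|^n\le\lim\|P_0(1/n)^n\Phi_{1/n}\|=\|e^{-H(0)}\Phi\|\le e^{-\mathcal E_0}.\qquad∎$$

**Remark 4.3.** Let $\tilde{\mathcal F}$ be a second copy of $\mathcal F$, with currents $\tilde J^a$. The inequality remains true on $\mathcal F\otimes\mathcal K\otimes\tilde{\mathcal F}$, for vectors $\Phi$ in the form domain of $L_0+\tilde L_0$, when each value of $b^a$ is a matrix plus a smeared current $\tilde J^a(u)$. Indeed, let $\Pi$ be a finite rank spectral projection of $\tilde L_0$. Apply the proposition to $\Pi b\Pi$ and $\Pi\Phi$. Then use $\|(J+\Pi b\Pi)\Pi\Phi\|\le\|(J+b)\Pi\Phi\|$ and let $\Pi$ increase to the identity.

## 5. Local energy and electric flux

### 5.1. Exchanging two copies locally

Regard $\mathcal F\otimes\tilde{\mathcal F}$ as the Fock space of $2d$ fermions. For a smooth real function $\alpha$, let $W_\alpha$ be the exponential of the $\mathfrak{so}(2d)$ current for which
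$$W_\alpha^*\psi W_\alpha=\psi\cos\alpha+\tilde\psi\sin\alpha,\qquad W_\alpha^*\tilde\psi W_\alpha=\tilde\psi\cos\alpha-\psi\sin\alpha .$$
Similar doublings are used in [DL83, DG99].

**Lemma 5.1.** *The unitary $W_\alpha$ commutes with $J^a(f)+\tilde J^a(f)$. It commutes with each summand if $f\sin\alpha=0$. If $f\cos\alpha=0$, then $W_\alpha^*\tilde J^a(f)W_\alpha=J^a(f)$. For a unit vector $\Psi\in\mathcal Q\otimes\mathcal K$ and $\Phi=W_\alpha(\Psi\otimes\Omega)$ we have*
$$\begin{aligned}\langle T(w)\rangle_\Phi&=\langle T(w\cos^2\alpha)\rangle_\Psi+\frac d{8\pi}\int w\alpha'^2,\\ \langle\tilde T(w)\rangle_\Phi&=\langle T(w\sin^2\alpha)\rangle_\Psi+\frac d{8\pi}\int w\alpha'^2 .\end{aligned}\tag{5.1}$$

*Proof.* Conjugation by a loop $\gamma$ acts on a current $J(F)$ by the pointwise adjoint action on $F$, up to a multiple of $\int\operatorname{tr}(\gamma^{-1}\gamma'F)$. Here that term vanishes, because $\operatorname{tr}t^a=0$. This proves the assertions about the currents.

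For (5.1), take $\Psi$ smooth and let $\mathsf G_\Psi(x,y)=\langle\psi(x)\cdot\psi(y)\rangle_\Psi$. The function $\mathsf G_\Psi-\mathsf G_\Omega$ is smooth and antisymmetric, and
$$\langle T(w)\rangle_\Psi=\frac i2\int w(x)\,\partial_y(\mathsf G_\Psi-\mathsf G_\Omega)\big|_{y=x}\,dx .$$
Since $\langle\tilde\psi\rangle_\Omega=0$, we have
$$\mathsf G_\Phi-\mathsf G_\Omega=\cos\alpha(x)\cos\alpha(y)\,(\mathsf G_\Psi-\mathsf G_\Omega)+\big(\cos(\alpha(x)-\alpha(y))-1\big)\mathsf G_\Omega .$$
Near the diagonal $\mathsf G_\Omega=\frac d{2\pi i(x-y-i0)}+O(x-y)$, and the first formula follows. The second is proved in the same way. ∎

### 5.2. The local energy bound

**Proposition 5.2.** *There are $g_0>0$ and $C$ with the following property. Let $g\le g_0$, and let $b$ be either zero or the background (2.2). Then every unit vector $\Psi\in\mathcal Q\otimes\mathcal K$ satisfies*
$$M(\Psi)\le C\big(1+\langle H(b)\rangle_\Psi-\mathcal E_0\big).$$

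*Proof.* The constants in this proof do not depend on $g$. Write $M=M(\Psi)$ and fix $j$. Let $\Delta=[j-3,j+4]\cap[0,L]$. Let $\beta$ and $\bar b$ be the averages of $f_x$ and $b(x)$ over $x\in\Delta$. Choose a local function $0\le\zeta\le1$ that equals $1$ on $K_j^4$.

Put $W=W_{\alpha_j}$ and $\Phi=W(\Psi\otimes\Omega)$. We apply Remark 4.3 to $\Phi$ and the background
$$\tilde b^a(x)=\begin{cases}b^a(x),&x\text{ to the left of }\Delta,\\ \bar b^a+\tilde J^a(\zeta\beta),&x\in\Delta,\\ b^a(x)+\tilde J^a(1),&x\text{ to the right of }\Delta.\end{cases}$$
We compare $\langle H(\tilde b)\rangle_\Phi$ with $\langle H(b)\rangle_\Psi$, omitting the index $a$. By (5.1),
$$\langle T(1)\rangle_\Phi\le\langle T(1)\rangle_\Psi-\langle T(\chi_j^2)\rangle_\Psi+C .$$

For $x$ to the left of $\Delta$, the operator $J(f_x)$ commutes with $W$. For $x$ to the right of $\Delta$, so does $J(f_x)+\tilde J(1)=(J+\tilde J)(f_x)+\tilde J(1-f_x)$. Since $\tilde J(1)\Omega=0$, the electric energy outside $\Delta$ is unchanged.

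For $x\in\Delta$ write
$$J(f_x)+\tilde b(x)=\big[J(\beta)+\tilde J(\zeta\beta)+\bar b\big]+J(f_x-\beta).$$
The bracket commutes with $W$, and the last term has zero integral over $\Delta$. Thus
$$\int_\Delta\|(J(f_x)+\tilde b)\Phi\|^2=|\Delta|\,\|(J(\beta)+\bar b)\Psi\|^2+|\Delta|\,\|J(\zeta\beta)\Omega\|^2+\int_\Delta\|J(f_x-\beta)\Phi\|^2 .$$
Similarly,
$$\int_\Delta\|(J(f_x)+b)\Psi\|^2=|\Delta|\,\|(J(\beta)+\bar b)\Psi\|^2+\int_\Delta\|(J(f_x-\beta)+b-\bar b)\Psi\|^2 .$$

In the difference of these two expressions the first terms cancel. So do the vacuum expectations of $J(f_x-\beta)^2$. The function $\zeta\beta$ is local, and $f_x-\beta$ is supported in $K_j^4$ and has bounded $H^{1/3}$ norm. By Lemma 3.3, the difference is at most $C(\|\Phi\|_\zeta^2+\|\Psi\|_\zeta^2)$. By (3.2), (5.1) and Lemma 3.2, this is at most $CM$.

We conclude that
$$\mathcal E_0\le\langle H(\tilde b)\rangle_\Phi\le\langle H(b)\rangle_\Psi-\langle T(\chi_j^2)\rangle_\Psi+C+Cg^2M .$$
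Also $T(\chi_j^2)\ge-C$ by (3.2). Maximizing over $j$ gives $M\le\langle H(b)\rangle_\Psi-\mathcal E_0+C+Cg^2M$. It remains to choose $g_0\le1/20$ with $Cg_0^2\le\frac12$. ∎

From now on $g_0$ is fixed and $g_0/2\le g\le g_0$.

### 5.3. The flux bound

Put $u_j=4\int_j^{j+1/4}f_x\,dx$. The operator $J^a(u_j)$ is the electric field averaged over $[j,j+\frac14]$. The function $u_j$ is not local, so Proposition 5.2 does not control this operator.

**Proposition 5.3.** *Let $\Psi$ be a normalized physical ground state without static charges. Then $\sum_a\|J^a(u_j)\Psi\|^2\le C$ for every $j$.*

*Proof.* Write $u=u_j$, $v=1-u$, $A^a=J^a(u)$ and $\nu=\sum_a\|A^a\Psi\|^2$. We may assume that $\nu\ge1$.

Let $\mathcal K=\mathbb C\mathsf e_0\oplus\mathfrak g_{\mathbb C}$, with $t^b\mathsf e_0=0$ and $t^b\mathsf e_a=i\sum_c\mathsf f_{bac}\mathsf e_c$. Define $\mathbf A\Psi=\sum_aA^a\Psi\otimes\mathsf e_a$. This vector lies in $\mathcal Q\otimes\mathcal K$, because $\Psi\in D(L_0)$. Let $b_0^a(x)=t^a1_{x>j+1}$.

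*Step 1. The energy of $\mathbf A\Psi$.* For $x>j+1$ we have $f_x=1$ on the support of $u$. By (2.1), this gives $(J^a(f_x)+t^a)\mathbf A=\mathbf AJ^a(f_x)$. Let $H_<$ be the operator $H(0)$ with the integral restricted to $[0,j+1]$. Using $H(0)\Psi=\mathcal E_0\Psi$, we obtain
$$D:=\langle H(b_0)-\mathcal E_0\rangle_{\mathbf A\Psi}=\frac12\sum_a\langle[A^a,[H_<,A^a]]\rangle_\Psi .$$

For even $f$, formula (2.1) gives
$$\sum_{a,b}[A^a,[J^b(f)^2,A^a]]=4h^\vee\sum_b\big(J^b(uf)^2-J^b(u^2f)J^b(f)\big).$$
The right-hand side does not change when $u$ is replaced by $v$. Hence
$$D=\frac{k\dim G}{4\pi}\int u'^2+g^2h^\vee\sum_a\int_0^{j+1}\big\langle J^a(vf_x)^2-J^a(v^2f_x)J^a(f_x)\big\rangle_\Psi\,dx .\tag{5.2}$$

We claim that $D\le C\sqrt\nu$. The integrand in (5.2) vanishes for $x\le j-2\delta$. For the remaining $x$, the functions $vf_x$, $v^2f_x$ and $f_x-u$ are supported in $K_j^1$ and have bounded $H^{1/3}$ norms. Omitting $a$ and $x$, we write the operator in (5.2) as
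$$:\!J(vf)^2\!:-:\!J(v^2f)J(f-u)\!:-\,J(v^2f)A+\langle J(v^2f)A\rangle_\Omega+\langle J(vf)^2-J(v^2f)J(f)\rangle_\Omega .$$

The first two terms have bounded expectations, by (3.5), Lemma 3.2 and Proposition 5.2. The function $\phi=\int_0^{j+1}v^2f_x\,dx$ is local and supported in $K_j^1$. By (3.3), the third term thus contributes at most $C\sqrt\nu$ after integration in $x$.

For the two scalar terms we use Douglas's formula for the $H^{1/2}$ inner product. For even real functions $p,q$ it reads
$$\langle J(p)J(q)\rangle_\Omega=\frac k{8\pi^2}\iint_{\mathbb T^2}\frac{(p(y)-p(z))(q(y)-q(z))}{\ell(y,z)^2}\,dy\,dz,\qquad\ell(y,z)=\frac{2L}\pi\Big|\sin\frac{\pi(y-z)}{2L}\Big| .$$
For the fourth term, integrated in $x$, the numerator is $(\phi(y)-\phi(z))(u(y)-u(z))$. For the fifth term, the numerators combine into $f(y)f(z)(v(y)-v(z))^2$. Both expressions are bounded by $C\min(1,\ell^2)$, and both vanish unless $y$ or $z$ lies in $K_j^1$. The two integrals are therefore bounded, and the claim follows.

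*Step 2. Shifting the flux.* Let $\sigma^a=|\mathsf e_a\rangle\langle\mathsf e_0|+|\mathsf e_0\rangle\langle\mathsf e_a|$. Apply Proposition 4.2 to the background $b_0^a+4s\sigma^a1_{(j,j+1/4)}$ and the vector $\Psi\otimes\mathsf e_0+\nu^{-1/2}\mathbf A\Psi$. This gives
$$0\le D/\nu+2g^2s\sqrt\nu+2g^2s^2(\dim G+1)\qquad\text{for all }s\in\mathbb R .$$
Optimizing in $s$, we get $g^2\nu^2\le2(\dim G+1)D\le C\sqrt\nu$. Hence $\nu\le C$. ∎

## 6. Screening operators: construction and estimates

In this section we use the facts (N1)–(N3) from the Appendix. For an interval $I$ of the circle, let $I'$ be the interior of its complement. We say that a bounded operator $\mathcal H_\lambda\to\mathcal H_\mu\otimes\mathcal K$ is *localized in $I$* if it intertwines the actions of $\mathcal A(I')$. The centre $Z$ acts on $\mathcal H_\lambda$ by a character $z_\lambda$, and on an irreducible representation $R$ by a character $z_R$.

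### 6.1. Localized isometries

**Lemma 6.1.** *Assume that $z_\lambda=z_\mu z_R$. For every interval $I$ there is a $G$-equivariant isometry $U:\mathcal H_\lambda\to\mathcal H_\mu\otimes R$ localized in $I$.*

*Proof.* By (N3), $\mathcal H_0\cong\mathcal H_0^{\otimes m}$ as representations of $G$, for every $m$. So $\mathcal H_0$ contains all tensor powers of $\mathbb C\oplus\mathfrak g_{\mathbb C}$. The adjoint representation of $G/Z$ is faithful and self-dual. Hence $\mathcal H_0$ contains every irreducible representation of $G/Z$ with infinite multiplicity. Consequently, $\mathcal H_0\otimes R$ contains every irreducible representation with central character $z_R$ with infinite multiplicity.

By (N1), there is a unitary $U_0:\mathcal H_\lambda\to\mathcal H_\mu$ localized in $I$. Define
$$\hat U:\mathcal H_\lambda\to\mathcal H_\mu\otimes L^2(G),\qquad(\hat U\Phi)(\gamma)=\gamma\,U_0\,\gamma^{-1}\Phi .$$
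This isometry is localized in $I$. It is equivariant when $L^2(G)$ carries the left regular representation. Its range therefore lies in $\mathcal H_\mu\otimes\mathcal L$, where $\mathcal L\subset L^2(G)$ is the subspace with central character $z_R$.

By the first paragraph, there is an equivariant isometry $B:\mathcal H_0\otimes\mathcal L\to\mathcal H_0\otimes R$. With $Y$ as in (N3), the map $a\mapsto Y^*(a\otimes1)Y$ is a normal, unital, equivariant homomorphism from $B(\mathcal H_0)$ to $\mathcal A(I)$. Apply it to the matrix entries of $B$, and let the resulting elements of $\mathcal A(I)$ act on $\mathcal H_\mu$. We obtain an equivariant isometry $\mathcal H_\mu\otimes\mathcal L\to\mathcal H_\mu\otimes R$ localized in $I$. Its composition with $\hat U$ is the required $U$. ∎

### 6.2. Smoothing and uniform estimates

Let neutral static charges be given. Choose integers $0\le j_i<L$ with $x_i\in[j_i,j_i+1]$. Put
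$$y_i=j_i+\frac13+\frac i{3(n+1)},\qquad s_0=\frac1{20(n+1)},\qquad I_i=[y_i-2s_0,\,y_i+2s_0].$$
The intervals $I_i$ are disjoint, and $I_i\subset(j_i+\frac13,j_i+\frac23)$. Each of the functions $\chi_j$ and $u_j$ is constant near each $I_i$.

**Proposition 6.2.** *Fix $M_0$. Let $\mathcal H\subset\mathcal F$ be an $L_0$-invariant irreducible module for the currents, and let $\mathcal K=\bigotimes R_i$. There is an equivariant contraction $X:\mathcal H\to\mathcal H\otimes\mathcal K$ with the following properties, where $C$ may also depend on $M_0$.*

1. *The operators $X$ and $X^*$ preserve smooth vectors and the domain of $L_0$, and $\|T(1)X-XT(1)\|\le C$.*
2. *If $f$ is constant near each $I_i$, then $\big(J^a(f)+\sum_if(y_i)t_i^a\big)X=XJ^a(f)$.*
3. *For every $j$, the operators $X$ and $X^*$ have norm at most $C$ with respect to $\|\cdot\|_{\chi_j}$.*
4. *If $\Psi\in\mathcal H\cap\mathcal Q$ is a unit vector with $M(\Psi)\le M_0$, then $\|X\Psi\|\ge\frac12$.*

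*Proof.* *Step 1. Construction.* Let $\mathcal H\cong\mathcal H_{\lambda_0}$. Every character of $Z$ occurs at level $k$, and the charges are neutral. We can therefore choose weights $\lambda_1,\dots,\lambda_n$ with $z_{\lambda_{i-1}}=z_{\lambda_i}z_{R_i}$ and $\lambda_n=\lambda_0$.

We use the angle $\theta=\pi x/L$, in which the modules do not depend on $L$. Put $\xi=\tan(\theta/2)$ and $I^s=\{|\xi|<s\}$. Let $U_i:\mathcal H_{\lambda_{i-1}}\to\mathcal H_{\lambda_i}\otimes R_i$ be given by Lemma 6.1 for the interval $I^{s_0}$. There are finitely many weights of level $k$, so these isometries can be taken from a fixed finite list.

Let $\rho$ be a smooth probability density on the universal cover of the Möbius group, supported near the identity. Define
$$U_{i,\rho}=\int\rho(m)\,\mathsf u(m)U_i\mathsf u(m)^*\,dm .$$
This is an equivariant contraction. It is localized in $I^{2s_0}$ if the support of $\rho$ is small. It converges strongly to $U_i$ as this support shrinks. The map $m\mapsto\mathsf u(m)U_{i,\rho}\mathsf u(m)^*$ is smooth in norm, so all iterated commutators of $U_{i,\rho}$ with the Möbius generators are bounded.

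Let $\varepsilon=\pi/2L$. Let $m_i$ be a lift of the Möbius map that sends the point with coordinate $\xi$ to the point $x\in\mathbb T$ with $\tan\varepsilon(x-y_i)=\varepsilon\xi$. Then $m_i(I^{2s_0})\subset I_i$. Transforming the vector fields $\partial_x$ and $\partial_\theta$, we find
$$\mathsf u(m_i)^*T(1)\mathsf u(m_i)=(1+\varepsilon^2)L_0+\tfrac12(1-\varepsilon^2)(L_1+L_{-1}),\tag{6.1}$$
$$\mathsf u(m_i)L_0\mathsf u(m_i)^*=T(w_i),\qquad w_i(x)=\tfrac12\big(\cos^2\varepsilon(x-y_i)+\varepsilon^{-2}\sin^2\varepsilon(x-y_i)\big).\tag{6.2}$$
These formulas hold for both the fermionic and the Sugawara generators. Set
$$X_i=\mathsf u(m_i)U_{i,\rho}\mathsf u(m_i)^*,\qquad\check U_i=\mathsf u(m_i)U_i\mathsf u(m_i)^*,\qquad X=X_n\cdots X_1 .$$
We choose $\rho$ in Step 3, independently of $L$ and of the positions.

*Step 2. Properties 1–3.* The coefficients in (6.1) are bounded, so $\|[T^{\mathfrak g}(1),X_i]\|\le C$. On $\mathcal H$, the operators $T(1)$ and $T^{\mathfrak g}(1)$ differ by a scalar. Together with the boundedness of the iterated commutators, this gives property 1.

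For property 2, write $f=(f-f(y_i))+f(y_i)$. Use the localization of $X_i$ for the first summand and its equivariance for the second.

If $\chi$ is supported in $I_i'$, then $X_i$ intertwines all the operators $J^a(\chi e_p)$, $p\in\mathbb Z$. By (3.1), it intertwines $T^{\mathfrak g}(\chi^2)$. Every smooth real function supported in $I_i'$ is a difference of two such squares. Therefore
$$[T^{\mathfrak g}(\chi_j^2),X_i]=\chi_j(y_i)^2\,[T^{\mathfrak g}(1),X_i].$$
Let $\mathsf N\ge1$ be the self-adjoint operator with quadratic form $\|\cdot\|_{\chi_j}^2$. By (3.1) and the last display, $\|\mathsf NX\Phi\|\le C\|\mathsf N\Phi\|$ on smooth vectors, which form a core for $\mathsf N$. The same holds for $X^*$. Interpolation with $\|X\|\le1$ gives property 3.

*Step 3. Property 4.* The operator $Z_{i,\rho}=(U_{i,\rho}-U_i)^*(U_{i,\rho}-U_i)$ commutes with $\mathcal A((I^{2s_0})')$. By (N2),
$$Z_{i,\rho}\le a_{i,\rho}:=\kappa\,\mathsf E(Z_{i,\rho})\in\mathcal A(I^{2s_0}).$$
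The elements $a_{i,\rho}$ are uniformly bounded. Since $\mathsf E$ is normal, they tend to zero $\sigma$-weakly as the support of $\rho$ shrinks.

Let $\check a_{i,\rho}$ be the image of $a_{i,\rho}$ under $m_i$. The isometries $\check U_1,\dots,\check U_{i-1}$ are localized away from $I_i$, so they intertwine $\check a_{i,\rho}$. Telescoping, we obtain
$$\|X\Psi-\check U_n\cdots\check U_1\Psi\|\le\sum_i\|(X_i-\check U_i)\check U_{i-1}\cdots\check U_1\Psi\|\le\sum_i\langle\check a_{i,\rho}\rangle_\Psi^{1/2}.\tag{6.3}$$

It remains to make the right-hand side small uniformly. Fix $i$. Let $\alpha$ be a local function that equals $\pi/2$ on $(y_i-1,y_i+1)$ and is supported in $(y_i-2,y_i+2)$. Let $\varrho'$ be the reduced density matrix of $W_\alpha(\Psi\otimes\Omega)$ on the second factor. Using the fermionic Möbius representation, put $\varrho=\mathsf u(m_i)^*\varrho'\mathsf u(m_i)$.

By Lemma 5.1, $\langle\check a_{i,\rho}\rangle_\Psi=\operatorname{tr}(\varrho\,a_{i,\rho})$. The function $w_i\sin^2\alpha$ is local. Hence (6.2), (5.1) and Lemma 3.2 give
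$$\operatorname{tr}(\varrho L_0)=\langle T(w_i\sin^2\alpha)\rangle_\Psi+\frac d{8\pi}\int w_i\alpha'^2\le CM_0,$$
with $C$ independent of $\rho$.

The density matrices on $\mathcal F$ satisfying this bound form a set that is compact in trace norm and does not depend on $L$. Thus $\operatorname{tr}(\varrho\,a_{i,\rho})\to0$ uniformly on this set. We can therefore fix $\rho$ so that the right-hand side of (6.3) is always at most $\frac12$. Since $\check U_n\cdots\check U_1$ is an isometry, property 4 follows. ∎

## 7. Proof of main results

We prove the bounds for $V^\delta$ in the units of Section 2.4, uniformly in $\delta$. The theorems then follow by letting $\delta\to0$ and rescaling.

### 7.1. Proof of Theorem 1

Proposition 4.2 gives $V^\delta\ge0$.

Decompose $\mathcal F$ into $L_0$-invariant irreducible modules. Both $H(0)$ and $G$ preserve the summands. So one summand $\mathcal H$ contains a normalized physical ground state $\Psi$ of $H(0)$. By Proposition 5.2, $M(\Psi)\le M_0$ for a constant $M_0$.

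Let $X$ be given by Proposition 6.2. The vector $X\Psi$ is physical, and $\|X\Psi\|\ge\frac12$. With $b$ as in (2.2), we have
$$V^\delta\|X\Psi\|^2\le\langle X\Psi,H(b)X\Psi\rangle-\langle X^*X\Psi,H(0)\Psi\rangle .\tag{7.1}$$
We estimate the right-hand side in three parts.

*Kinetic energy.* Its contribution is $\langle X\Psi,[T(1),X]\Psi\rangle$. This is bounded by property 1.

*Cells without static charges.* Let $x\in(j,j+1)$ with $j\notin\{j_1,\dots,j_n\}$. Near $I_i$, the function $f_x$ equals $1$ if $x_i<x$ and $0$ otherwise. By property 2,
$$(J^a(f_x)+b^a(x))X=XJ^a(f_x).$$
So the two electric terms in (7.1) cancel exactly for these $x$.

*Cells with static charges.* There are at most $n$ of them. Fix one, with index $j$, and put
$$|\Phi|_j^2=\|\Phi\|_{\chi_j}^2+\sum_a\|J^a(u_j)\Phi\|^2 .$$
By Lemma 3.2 and Proposition 5.3, $|\Psi|_j\le C$. By properties 2 and 3, the operators $X$ and $X^*$ are bounded in this norm. Thus $|X\Psi|_j$ and $|X^*X\Psi|_j$ are also bounded.

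For $x\in(j,j+1)$, split the electric field as
$$E^a(x)=\big(J^a(u_j)+b^a(x)\big)+J^a(f_x-u_j),$$
and expand its square. The square of the first summand is controlled by $|\cdot|_j$. The cross terms with $b^a(x)$ are controlled by (3.4). The cross terms with $J^a(u_j)$ involve the local function $\int_j^{j+1}(f_x-u_j)\,dx$, and are controlled by (3.3). The normal ordered square of the last summand is controlled by (3.5). Altogether,
$$\Big|\sum_a\int_j^{j+1}\langle E^a(x)\Phi,E^a(x)\Phi'\rangle\,dx-\gamma_j\langle\Phi,\Phi'\rangle\Big|\le C|\Phi|_j|\Phi'|_j,$$
where $\gamma_j=\sum_a\int_j^{j+1}\|J^a(f_x-u_j)\Omega\|^2dx$.

The same estimate holds for $b=0$, with the same $\gamma_j$. This constant diverges as $\delta\to0$. However, it cancels in (7.1), because $\langle X\Psi,X\Psi\rangle=\langle X^*X\Psi,\Psi\rangle$.

The right-hand side of (7.1) is therefore at most $C$. Hence $V^\delta\le4C\le(8C/g_0)\,g$. ∎

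### 7.2. Proof of Theorem 2

The bound $V^\delta\le Cg$ was just proved. For the other upper bound, take as a trial state the ground state without static charges, tensored with the invariant unit vector in $R\otimes\bar R$. That vector is annihilated by $t_1^a+t_2^a$, and $t_1^a$ has zero expectation in it. The trial state thus has energy $\mathcal E_0+\frac12C_Rg^2r$.

We turn to the lower bound. Let $\Psi$ be a normalized physical ground state with the two charges. By Proposition 5.2 and the upper bound, $M(\Psi)\le C$. Let $\epsilon=\min(r,\epsilon_0)$, where $\epsilon_0\le\frac12$ is chosen below.

Let $\phi_+$ and $\phi_-$ be the averages of $f_x$ over $\Delta_+=(x_1,x_1+\epsilon)$ and $\Delta_-=(x_1-\epsilon,x_1)$. If $x_1<\epsilon$, we put $\phi_-=0$ instead. Define
$$\nu_+=C_R+\sum_a\langle t_1^aJ^a(\phi_+)\rangle_\Psi,\qquad\nu_-=\sum_a\langle t_1^aJ^a(\phi_-)\rangle_\Psi .$$
Apply Proposition 4.2 to $\Psi$ and the backgrounds $b^a+s\,t_1^a1_{\Delta_\pm}$. This gives
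$$0\le V^\delta+g^2\epsilon\big(s\nu_\pm+\tfrac12s^2C_R\big)\qquad\text{for all }s\in\mathbb R .$$
Optimizing in $s$, we get
$$V^\delta\ge\frac{g^2\epsilon}{2C_R}\,\nu_\pm^2 .\tag{7.2}$$
When $x_1<\epsilon$, the inequality for $\nu_-=0$ holds trivially.

The function $\phi_+-\phi_-$ takes values in $[0,1]$, is supported in $K_{j_1}^1$, and has integral at most $3\epsilon$. By (3.4) and Lemma 3.2,
$$|\nu_+-\nu_--C_R|\le C\sqrt\epsilon .$$
Choose $\epsilon_0$ so that the right-hand side is at most $C_R/2$. Then $\max|\nu_\pm|\ge C_R/4$, and (7.2) gives
$$V^\delta\ge\frac{C_R}{32}\,g^2\min(r,\epsilon_0)\ge c\min(g^2r,g).\qquad∎$$

Theorem A follows, since $\min(1,gr)$ and $1-e^{-gr}$ are comparable.

## Appendix A. Positive energy representations of loop groups

We collect here the known results used above.

### A.1. Modules and energy bounds

The facts in this subsection can be found in [GO86, GW84, BS90].

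At level $k$ there are finitely many irreducible unitary highest weight modules $\mathcal H_\lambda$. The vacuum module $\mathcal H_0$ is generated by $\Omega$ and contains $\mathbb C\oplus\mathfrak g_{\mathbb C}$. Minuscule weights are allowed at every level $k\ge1$, so every character of $Z$ equals some $z_\lambda$.

Each module carries the Sugawara operators
$$L_m^{\mathfrak g}=\frac1{2(k+h^\vee)}\sum_{a,p}:\!J^a_pJ^a_{m-p}\!:\,,\qquad T^{\mathfrak g}(w)=\frac\pi L\sum_m\hat w_mL_m^{\mathfrak g}.\tag{A.1}$$
For the $\mathfrak{so}(d)$ currents on $\mathcal F$, these are the fermionic operators $L_m$.

The space $\mathcal F$ is an orthogonal sum of $L_0$-invariant copies of the $\mathcal H_\lambda$. On each copy, $L_0-L_0^{\mathfrak g}$ is a scalar. The generators with $m=0,\pm1$, fermionic or Sugawara, integrate to a unitary representation $\mathsf u$ of the universal cover of the Möbius group. It commutes with $G$ and acts on the currents by reparametrization.

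For smooth $f$ and $s\ge0$, the operator $J^a(f)$ is bounded from $D(L_0^{s+1/2})$ to $D(L_0^s)$, and depends continuously on $f$. For smooth real $w$, the operators $T(w)$ and $T^{\mathfrak g}(w)$ are $L_0$-bounded, both as operators and as forms. They and the $J(F)$ are essentially self-adjoint on smooth vectors. The unitaries $e^{iJ(F)}$ are bounded on every $D(L_0^s)$.

### A.2. Local algebras

For a non-empty, non-dense open interval $I$, let $\mathcal A(I)$ be the von Neumann algebra on $\mathcal H_0$ generated by the $e^{iJ(F)}$ with $F$ supported in $I$. Algebras of disjoint intervals commute.

**(N1) Local equivalence** ([GF93, Section IV], [TL97, IV.2.4.1]). For every $I$ and $\lambda$, there is a unitary $\mathcal H_0\to\mathcal H_\lambda$ that intertwines all $e^{iJ(F)}$ with $F$ supported in $I$. In particular, $\mathcal A(I)$ acts faithfully and normally on each $\mathcal H_\lambda$ and on $\mathcal F$, compatibly with $G$ and the Möbius group.

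**(N2) Finite index** ([Was98] for $SU(N)$, [Ten24, Theorem A] in general). On each $\mathcal H_\lambda$, the inclusion of $\mathcal A(I)$ in the commutant of $\mathcal A(I')$ has finite index. Hence there are a normal conditional expectation $\mathsf E$ from this commutant onto $\mathcal A(I)$ and a constant $\kappa<\infty$ such that $a\le\kappa\,\mathsf E(a)$ for all $a\ge0$ [PP86, Lon89].

**(N3) Split property** ([BDL07], [DL84]). If $\bar I_0\subset I$, then $\mathcal A(I_0)\subset\mathcal A(I)$ is a standard split inclusion with respect to $\Omega$. Its canonical unitary $Y:\mathcal H_0\to\mathcal H_0\otimes\mathcal H_0$ satisfies $YaY^*=1\otimes a$ for all $a$ in the commutant of $\mathcal A(I)$. It is equivariant for unitaries that preserve both algebras and fix $\Omega$, in particular for $G$.
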